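\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Err}{\mathcal{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ip}[2]{\langle #1,\, #2\rangle}

\begin{document}

\title{On Optimal Higher-Order Acceleration in General Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The accelerated $p$-th order gradient method couples a regularized Taylor step with mirror descent, and has error $O(1/N^p)$ after $N$ steps. We show that mirror descent can be replaced by any strategy for a simple cutting game, in any norm and on any compact convex set. We construct new strategies from log-concave mixtures of distance generating functions. We also show that every deterministic lower bound for Lipschitz objectives transfers to all orders of smoothness with no logarithmic loss.

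Together, these results determine the deterministic oracle complexity of minimizing an $\ell_b$-smooth convex function over the $\ell_a$ ball up to a constant factor, for all $1\le a,b\le\infty$, all orders of smoothness, all dimensions and all accuracies. For example, in high dimension the optimal error is $\Theta(1/N^{2p-1})$ on the $\ell_1$ ball with Euclidean smoothness, and $\Theta(1/N^{p-1})$ on the cube with $\ell_\infty$ smoothness. Both were known only up to logarithmic factors.
\end{abstract}

\section{Introduction}

Consider the problem of minimizing a convex function over a convex set $\X\subseteq\R^d$:
\[
f^*=f(x^*)=\min_{x\in\X}f(x).
\]
If $\nabla^{p-1}f$ is $L$-Lipschitz, we can improve a point $x$ by minimizing the Taylor polynomial $f_{p-1}(\cdot\,;x)$ plus a penalty:
\begin{equation}\label{Eq:Intro}
y=\arg\min_{u\in\X}\Big\{f_{p-1}(u;x)+\frac{2L}{p}\|u-x\|^p\Big\}.
\end{equation}
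Repeating this step $N$ times gives error $O(1/N^{p-1})$. Extending work of Nesterov~\cite{Nes08}, Wibisono and Wilson~\cite[Theorem~6]{WW} (see also Baes~\cite{Baes}) take the step from a point $x=(1-\tau)y+\tau z$, where $z$ follows mirror descent. If the distance generating function $h$ is uniformly convex of order $p$ in the Euclidean norm, they obtain
\begin{equation}\label{Eq:WW}
f(y_N)-f^*\le O\Big(\frac{L\,D_h(x^*,x_0)}{N^p}\Big),
\end{equation}
where $D_h$ is the Bregman divergence. In this paper we isolate the one property of the sequence $z$ that acceleration needs. It can be achieved without a uniformly convex $h$, and often much faster than mirror descent achieves it.

\subsection{Summary of Results}

In Section~\ref{Sec:Acc} we study a \emph{cutting game} on $\X$, whose value $\sigma_T$ after $T$ rounds depends only on $\X$ and the norm. Any strategy for this game accelerates~\eqref{Eq:Intro}, with two oracle calls per iteration and no line search. The minimax error $\Err_p(N)$ after $N$ calls (with $L=1$) therefore satisfies
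\[
\Err_p(N)\le C_p\,\frac{\bar\sigma_N^{\,p}}{N^{p-1}},
\]
where $\bar\sigma_N$ is a geometric mean of values $\sigma_T$ with $T\le N$ (Theorem~\ref{Thm:Upper}). This holds for every norm, every compact convex set and every real $p>1$. The strategy given by mirror descent recovers~\eqref{Eq:WW}.

In Section~\ref{Sec:Mix} we construct better strategies. We replace $h(x)$ by a jointly convex family $h(x,y)$, minimize over $x$, and integrate over $y$ against a log-concave measure.

In Section~\ref{Sec:Lower} we prove, in the same generality, that
\[
\Err_p(N)\ge c_p\,\frac{\Err_1(N)^p}{N^{p-1}},
\]
where $\Err_1$ is the minimax error for Lipschitz objectives (Theorem~\ref{Thm:Lower}).

In Section~\ref{Sec:Rates} we show that the two bounds meet when $\X$ is the unit $\ell_a$ ball and the norm is $\ell_b$. For $1\le n\le d$, let
\begin{equation}\label{Eq:Omega}
\omega(n)=
\begin{cases}
d^{(1/b-1/a)_+}\;n^{-(1/a-1/b)_+-1/\max\{b,2\}}, & (a,b)\ne(1,1),\\[2pt]
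\min\big\{1,\sqrt{\log(ed/n)/n}\big\}, & (a,b)=(1,1).
\end{cases}
\end{equation}
Our main result (Theorem~\ref{Thm:Main}) is that for all $1\le a,b\le\infty$, all $p\ge1$ and all $d,N\ge1$,
\begin{equation}\label{Eq:Main}
c\,\frac{\omega(\min\{N,d\})^p}{N^{p-1}}\,e^{-CN/d}
\;\le\;\Err_p(N)\;\le\;
C\,\frac{\omega(\min\{N,d\})^p}{N^{p-1}}\,e^{-cN/d},
\end{equation}
where $c,C>0$ depend only on $a,b,p$. For $N\le d$ this includes the following rates.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{ll}
\hline
Geometry & Order of $\Err_p(N)$\\
\hline
$a=1$, $b=2$ & $N^{-(2p-1)}$\\
$a\le b$, $b\ge2$ & $N^{-(p-1+p/a)}$\\
$a\le b$, $1<b\le2$ & $N^{-(3p/2-1+p/a-p/b)}$\\
$a=b=1$ & $N^{-(p-1)}\min\{1,\log(ed/N)/N\}^{p/2}$\\
$a=b=\infty$ & $N^{-(p-1)}$\\
\hline
\end{tabular}
\end{center}
We count oracle calls only, and make no claim about arithmetic cost. Our lower bounds concern deterministic methods.

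\subsection{Notation and Preliminaries}

Throughout, $\X\subset\R^d$ is nonempty, compact and convex, with diameter $D$ in a norm $\|\cdot\|$. The dual norm is $\|\cdot\|_*$. The norm of a multilinear form is its supremum over unit vectors. We write $B_a$ for the unit $\ell_a$ ball, $a^*$ for the conjugate exponent, and $\KL$ for relative entropy.

For real $p>1$, let $r=\lceil p\rceil-1$. The class $\F_p(L)$ consists of the convex $C^r$ functions $f\colon\R^d\to\R$ with
\[
\|\nabla^rf(x)-\nabla^rf(y)\|\le L\|x-y\|^{p-r}\qquad\text{for all }x,y.
\]
An oracle call at $x$ returns $f(x),\nabla f(x),\dots,\nabla^rf(x)$. As in~\cite{WW}, the case $p=2$ is that of Lipschitz gradients. The class $\F_1(L)$ consists of the $L$-Lipschitz convex functions, and its oracle returns the value and an arbitrary subgradient.

We let $\Err_p(N)$ be the infimum, over deterministic methods that make $N$ calls and output a point $\hat x\in\X$, of the worst value of $f(\hat x)-f^*$ on $\F_p(1)$. On $\F_p(L)$ the error is $L$ times larger. Calls may be made anywhere in $\R^d$, although our methods make them only in $\X$.

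We use two standard facts. Pr\'ekopa's theorem~\cite{Pre} says that integrating a log-concave function over some of its variables gives a log-concave function. The Gibbs inequality says that for probability measures $\pi,\nu$ and a function $U\ge0$,
\begin{equation}\label{Eq:Gibbs}
-\log\int e^{-U}d\nu\;\le\;\KL(\pi\|\nu)+\int U\,d\pi,
\end{equation}
with equality when $d\pi\propto e^{-U}d\nu$.

\subsection{Accelerated methods in matched geometry}

For $a=b=2$, the rate~\eqref{Eq:WW} was improved to $N^{-(3p-2)/2}$, up to a logarithm, by Monteiro and Svaiter~\cite{MS} for $p=3$ and by Gasnikov et al.~\cite{Gas} in general. Kovalev and Gasnikov~\cite{KG} and Carmon et al.~\cite{Car} removed the logarithm, matching the lower bound of Arjevani, Shamir and Shiff~\cite{ASS}. For $p=2$, Obozov and Gasnikov~\cite{OG} found the Euclidean complexity in every dimension.

Contreras, Guzm\'an and Mart\'inez-Rubio~\cite{CGM} treated all $a=b$ and all $p$ in high dimension (see also~\cite{ABJS}). Their lower bounds cover randomized methods but lose logarithmic factors. Such a loss is already present in the deterministic bound of Guzm\'an and Nemirovski~\cite{GN} for the cube with $p=2$.

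\subsection{Accelerated methods in mismatched geometry}

When $a<\min\{b,2\}$, the classical rates do not reach the known lower bounds, and Guzm\'an~\cite{Guz} asked for the true complexity. Ouyang~\cite{Ouy} obtained $O(1/N^3)$ for quadratics with $(a,b)=(1,2)$. Bullins, Guzm\'an, Mart\'inez-Rubio and Molina~\cite{BGMM,MG,MBGM} answered the question for $p\le2$, up to logarithmic factors. Loginov et al.~\cite{Log} treated $(a,b)=(1,2)$ for all $p$. They proved the lower bound $\Omega(1/N^{2p-1})$, also for randomized methods, and an upper bound within logarithmic factors, which for $p=2$ is $O(\log(2N)\log(2d)/N^3)$. They also removed the logarithms for quadratics with $a<b=2$.

The smooth methods of~\cite{MBGM,Log} control the total movement of a point chosen from a shrinking convex set. The principle that each step yields either descent or a deep cut appears in~\cite{MBGM,OG}, and cuts generated by Taylor steps appear in~\cite{Log}. Section~\ref{Sec:Acc} is a version of this principle that needs no bound on movement. The constructions that remove the logarithms are in Sections~\ref{Sec:Mix} and~\ref{Sec:Lower}. To our knowledge, for $p>2$ even the exponent in~\eqref{Eq:Main} is new when $1<a<\min\{b,2\}$ or $a=1<b<2$.

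\section{Accelerated higher-order cutting methods}\label{Sec:Acc}

In this section we define the cutting game and couple its strategies with the Taylor step.

\subsection{The cutting game}

Let $\G$ be a compact convex symmetric set of linear functionals. In round $t$ we propose a point $z_t$, and an opponent answers with some $g_t\in\G$. A strategy has \emph{margin $\sigma$ in $T$ rounds} if, for every sequence of answers,
\begin{equation}\label{Eq:Game}
\max_{u\in\X}\;\min_{1\le t\le T}\;\ip{g_t}{z_t-u}\le\sigma.
\end{equation}
Let $\sigma_T(\X,\G)$ be the infimum of such margins. It is nonincreasing in $T$, and it is monotone and positively homogeneous in each of $\X$ and $\G$. We write $\sigma_T$ when $\G$ is the dual unit ball. In that case $\sigma_1\ge D/2$.

\begin{lemma}\label{Lem:Feas}
If some strategy has margin $\sigma$ in $T$ rounds, then some strategy with all proposals in $\X$ has margin $2\sigma$ in $T$ rounds.
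\end{lemma}
\begin{proof}
Simulate the given strategy, and let $w$ be its current proposal. If some $z\in\X$ satisfies $\max_{g\in\G}\ip{g}{w-z}\le\sigma$, propose $z$ and pass the answer to the simulation. Otherwise the minimax theorem gives $g\in\G$ with $\ip{g}{w-u}>\sigma$ for all $u\in\X$. Pass this $g$ to the simulation without using a real round.

After $T$ simulated rounds, every $u\in\X$ has a round with $\ip{g}{w-u}\le\sigma$. That round must be real, and in it $\ip{g}{z-u}\le2\sigma$.
\end{proof}

If we answer each proposal with a subgradient and output the best proposal, we obtain
\begin{equation}\label{Eq:Lip}
\Err_1(N)\le2\sigma_N.
\end{equation}

\subsection{Accelerated $p$-th order cutting method}

Fix $p>1$ and $f\in\F_p(L)$. For $x\in\X$, the \emph{Taylor step} chooses
\begin{equation}\label{Eq:Step}
y^+\in\arg\min_{u\in\X}\Big\{f_r(u;x)+\frac{2L}{p}\|u-x\|^p\Big\},
\end{equation}
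where $f_r(\cdot\,;x)$ is the Taylor polynomial of degree $r$ at $x$. The next lemma adapts~\cite[Lemma~4]{WW} to constraints and general norms. We prove it in Appendix~\ref{App:Step}.

\begin{lemma}\label{Lem:Step}
Let $\rho=\|y^+-x\|$. From the oracle answers at $x$ and $y^+$ we can form a vector $g$ such that
\[
\ip{g}{x-y^+}\ge L\rho^p,\qquad \|g\|_*\le3L\rho^{p-1},\qquad
f(u)\ge f(y^+)+\ip{g}{u-y^+}\quad\text{for all }u\in\X.
\]
\end{lemma}

The method runs in stages. A stage receives a point $y\in\X$, its value, a bound $\Delta>0$ on $f(y)-f^*$, and a strategy with proposals in $\X$ and margin $\sigma>0$ in $T$ rounds. It sets
\begin{equation}\label{Eq:Param}
\varepsilon=6\sigma L^{1/p}\Big(\frac{\Delta}{T}\Big)^{1-1/p},\qquad
\tau=\min\Big\{1,\frac{2\Delta}{T\varepsilon}\Big\}.
\end{equation}
With $z$ denoting the current proposal, it repeats the following iteration.
\begin{enumerate}
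\item Take the Taylor step from $x=(1-\tau)y+\tau z$, obtaining $y^+$ and $g$. If $g=0$, return $y^+$, which is optimal.
\item If $(1-\tau)\big(f(y)-f(y^+)\big)<\tau\varepsilon/2$, make a \emph{cut}: answer $z$ with $g/\|g\|_*$ and move to the next proposal. Otherwise keep $z$.
\item If $f(y^+)<f(y)$, replace $y$ by $y^+$.
\end{enumerate}
The stage returns $y$ after $T$ cuts or $2T$ iterations, whichever comes first.

\subsection{Convergence analysis}

\begin{proposition}\label{Prop:Stage}
A stage makes at most $4T$ oracle calls and returns $y\in\X$ with $f(y)-f^*\le\varepsilon$.
\end{proposition}
\begin{proof}
Each iteration makes two calls. Suppose the returned point has error greater than $\varepsilon$. Then so does every $y^+$ in the stage. From~\eqref{Eq:Param} we have $\varepsilon\ge2L(3\sigma)^p\tau^{p-1}$. Hence, at every cut, Lemma~\ref{Lem:Step} gives
\begin{align*}
\tau\ip{g}{z-x^*}
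&=\ip{g}{x-y^+}+(1-\tau)\ip{g}{y^+-y}+\tau\ip{g}{y^+-x^*}\\
&\ge L\rho^p-(1-\tau)\big(f(y)-f(y^+)\big)+\tau\big(f(y^+)-f^*\big)\\
&>L\rho^p+\tau\varepsilon/2
\;\ge\;L\big(\rho^p+(3\tau\sigma)^p\big)
\;\ge\;3L\rho^{p-1}\tau\sigma
\;\ge\;\tau\sigma\|g\|_*.
\end{align*}
By~\eqref{Eq:Game} with $u=x^*$, there are fewer than $T$ cuts.

An iteration without a cut has $\tau<1$ and lowers $f(y)$ by at least $\tau\varepsilon/2=\Delta/T$. There are therefore fewer than $T$ of these as well. So neither stopping condition was reached, a contradiction.
\end{proof}

We now chain stages of doubling length. For $N\ge8$, let $J=\lfloor\log_2N\rfloor-3$, so that $N/16<2^J\le N/8$. Define
\[
\bar\sigma_N=\prod_{i=0}^{J}\big(\sigma_{2^{J-i}}\big)^{\pi_i},\qquad
\pi_i=\frac1p\Big(1-\frac1p\Big)^i\ \ (i<J),\qquad \pi_J=\Big(1-\frac1p\Big)^J.
\]
These weights satisfy
\begin{equation}\label{Eq:Weights}
\sum_i\pi_i=1,\qquad \pi_0\ge\frac1p,\qquad \sum_i i\,\pi_i\le p-1.
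\end{equation}

\begin{theorem}\label{Thm:Upper}
For every norm, every $\X$, every $p>1$ and every $N\ge8$,
\[
\Err_p(N)\le C_p\,\frac{\bar\sigma_N^{\,p}}{N^{p-1}},
\]
where $C_p$ depends only on $p$. In particular, if $\alpha\ge0$ and $\sigma_T\le AT^{-\alpha}$ for all $T$, then $\Err_p(N)\le C_{p,\alpha}\,A^p/N^{p-1+\alpha p}$.
\end{theorem}
\begin{proof}
Let $L=1$. We may treat each $\sigma_T$ as positive and attained, by using slightly larger numbers and passing to the limit. Put $\varepsilon_j=(12\sigma_{2^j})^p\,2^{-j(p-1)}$.

By Lemma~\ref{Lem:Step}, one Taylor step from any point of $\X$ has error at most
\begin{equation}\label{Eq:Init}
\|g\|_*D\le3D^p\le\varepsilon_0.
\end{equation}
Set $\Delta_0=\varepsilon_0$. For $j=1,\dots,J$, run a stage with $T=2^j$ and $\Delta=\Delta_{j-1}$, using the strategy of margin $2\sigma_T$ from Lemma~\ref{Lem:Feas}. Its error is at most $\Delta_j=\varepsilon_j^{1/p}\Delta_{j-1}^{1-1/p}$. The total number of calls is at most $2+\sum_{j=1}^J2^{j+2}\le N$. By~\eqref{Eq:Weights},
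\[
\Delta_J=\prod_{i=0}^J\varepsilon_{J-i}^{\pi_i}\le(12\bar\sigma_N)^p\,2^{(p-1)^2}\,2^{-J(p-1)},
\]
which proves the first claim. For the second, \eqref{Eq:Weights} gives $\bar\sigma_N\le2^{\alpha(p+3)}AN^{-\alpha}$.
\end{proof}

\paragraph{Example: Mirror descent.}
Suppose $D_h(y,x)\ge\frac1m\|y-x\|^m$ for some $m\ge2$, and $D_h(u,z_1)\le H$ for all $u\in\X$. Mirror descent with step $\eta$ satisfies the usual inequality
\[
\eta\ip{g_t}{z_t-u}\le D_h(u,z_t)-D_h(u,z_{t+1})+\big(1-\tfrac1m\big)\eta^{m/(m-1)}.
\]
Summing, with $\eta=(mH/T)^{1-1/m}$, gives $\sigma_T\le(mH/T)^{1/m}$. When a bound $H$ on $D_h(x^*,x_0)$ is known, Theorem~\ref{Thm:Upper} thus yields~\eqref{Eq:WW} for $m=p$, and the rate $N^{-(3p-2)/2}$ of~\cite{KG,Car} for $m=2$. The choice $h=\frac{2^{a-2}}{a}\|\cdot\|_a^a$ with $m=a$ gives
\begin{equation}\label{Eq:MD}
\sigma_T(B_a,B_{a^*})\le2T^{-1/a}\qquad(2\le a\le\infty),
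\end{equation}
where the case $a=\infty$ is trivial.

\section{Mixtures of distance generating functions}\label{Sec:Mix}

Mirror descent proposes the minimizer of a convex function. The center of gravity method~\cite{NY} proposes the mean of a log-concave measure. In this section we combine the two.

\subsection{The center of a mixture}

Let $K$ be a compact convex set and $Y$ a convex set, both finite-dimensional. Let $\nu$ be a probability measure on $Y$ with a log-concave density on the affine hull of $Y$. A \emph{family} is a continuous convex function $h\colon K\times Y\to[0,\infty)$ that is strictly convex in its first argument.

Let $U(y)=\min_{x\in K}h(x,y)$, and let $x(y)$ be the minimizer, which is continuous in $y$. We define the \emph{energy} of $h$, a probability measure $\mu$, and the \emph{center} $z$ by
\[
\E(h)=-\log\int e^{-U}d\nu\ge0,\qquad
d\mu=e^{\E(h)-U}d\nu,\qquad
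z=\int\big(x(y),y\big)\,d\mu(y).
\]
The law of $(x(y),y)$ need not be log-concave. Nevertheless, it satisfies a form of Gr\"unbaum's inequality~\cite{Gru}.

\begin{lemma}\label{Lem:Center}
Let $\ell$ be a linear functional of $(x,y)$. With $\mu$-probability at least $1/5$ over $y$, there is $x\in K$ such that $\ell(x,y)\ge\ell(z)$ and $h(x,y)\le U(y)+2$.
\end{lemma}
\begin{proof}
Let $U_s(y)=\min\{h(x,y):x\in K,\ \ell(x,y)\ge s\}$, with $\min\emptyset=\infty$. This function is convex in $(s,y)$. By Pr\'ekopa's theorem,
\[
\Phi(s)=e^{\E(h)}\int e^{-U_s}d\nu=\int e^{U-U_s}d\mu\in[0,1]
\]
is log-concave.

Draw $y$ from $\mu$ and put $\xi=\ell(x(y),y)$, so that $\EE\xi=\ell(z)$. Since $U_s(y)=U(y)$ whenever $\xi\ge s$, we have $\Phi(s)\ge\mu(\xi\ge s)$. It follows that $\mu(\Phi(\xi)\le t)\le t$ for all $t\in[0,1]$, and hence $\EE[-\log\Phi(\xi)]\le1$. Jensen's inequality now gives $\Phi(\ell(z))\ge e^{-1}$.

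If $P$ is the probability in the statement, then $\Phi(\ell(z))\le P+e^{-2}$. Thus $P\ge e^{-1}-e^{-2}>1/5$.
\end{proof}

\subsection{Margin bound via the energy functional}

We play the cutting game in the vector space of pairs $(x,y)$, on a set $\X$ that need not lie in $K\times Y$. To each possible answer $\ell\in\G$ we attach a continuous convex penalty $Q_\ell\colon Y\to[0,\infty)$.

\begin{proposition}\label{Prop:Mix}
Suppose that a family $h$ and numbers $s,H>0$ satisfy the following conditions.
\begin{enumerate}
\item[(a)] If $\ell\in\G$, $Q_\ell(y)\le1$, and $x,x'\in K$ satisfy $\ell(x-x',0)\ge s$, then
\[
h(x,y)+h(x',y)-2h\big(\tfrac{x+x'}2,y\big)\ge3.
\]
\item[(b)] For every $u\in\X$ there is a random point $w=(x,y)\in K\times Y$ such that
\[
\KL\big(\mathrm{law}(y)\,\|\,\nu\big)+\EE\,h(w)\le H,\qquad
\sup_{\ell\in\G}\EE\Big[Q_\ell(y)+\frac{|\ell(w-u)|}{s}\Big]\le\frac1{16}.
\]
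\end{enumerate}
Then $\sigma_T(\X,\G)\le2s$ for all $T>16H$.
\end{proposition}
\begin{proof}
Let $h_0=h$. In round $t$, propose the center $z_t$ of $h_{t-1}$. On receiving $\ell_t$, define the family
\[
h_t(w)=h_{t-1}(w)+Q_{\ell_t}(y)+\Big(2+\frac{\ell_t(w-z_t)}{s}\Big)_+,\qquad w=(x,y).
\]
Write $U^t(y)=\min_xh_t(x,y)$, and note that $U^t\ge U^{t-1}$.

We first show that the energy grows. Let $y$ and $x$ be as in Lemma~\ref{Lem:Center}, applied to $h_{t-1}$ and $\ell_t$. Suppose that $h_t(x',y)<U^{t-1}(y)+1$ for some $x'$. Then both added terms are below $1$ at $(x',y)$, so $Q_{\ell_t}(y)<1$ and $\ell_t(x-x',0)>s$. Since $h_{t-1}-h$ is convex, (a) gives
\[
2h_{t-1}\big(\tfrac{x+x'}2,y\big)\le h_{t-1}(x,y)+h_{t-1}(x',y)-3<2U^{t-1}(y),
\]
which is impossible. Thus $U^t\ge U^{t-1}+1$ with probability at least $1/5$ under the measure $\mu$ of $h_{t-1}$. Consequently
\[
\E(h_t)-\E(h_{t-1})\ge-\log\Big(1-\frac{1-e^{-1}}5\Big)\ge\frac18.
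\]

Now suppose that some $u\in\X$ has $\ell_t(z_t-u)>2s$ for all $t\le T$. Then the last term in the definition of $h_t$ is at most $|\ell_t(w-u)|/s$. With $w$ as in (b), inequality~\eqref{Eq:Gibbs} yields
\[
\frac T8\le\E(h_T)\le\KL\big(\mathrm{law}(y)\,\|\,\nu\big)+\EE\,h_T(w)\le H+\frac T{16}.
\]
Hence $T\le16H$.
\end{proof}

\subsection{Examples}

\paragraph{Laplace mixture.}
Take $K=\{0\}$, $Y=\R^d$ and $h=Q_\ell=0$, so that (a) is vacuous. Let $\nu$ be the law of a vector $\eta$ whose coordinates are independent with density $\frac12e^{-|t|}$. For $u\in\R$ and $0<\theta\le1$, direct computation gives
\begin{equation}\label{Eq:Laplace}
\KL(u+\theta\eta_1\,\|\,\eta_1)\le|u|+\log\frac1\theta,\qquad
\KL(u+\eta_1\,\|\,\eta_1)=|u|+e^{-|u|}-1\le\min\{|u|,u^2\}.
\end{equation}
Also $\EE|\ip{g}{\eta}|\le\sqrt2\|g\|_2$. For $\X=dB_1$ and $\G=B_2$, the choice $y=u+\theta\eta$ therefore satisfies (b) with $s=23\theta$ and $H=d\log(e/\theta)$. Take $\theta=e^{1-T/(17d)}$. Since $B_a\subseteq d^{1-1/a}B_1$ and $B_{b^*}\subseteq d^{(1/b-1/2)_+}B_2$, we obtain, for all $a$ and $b$,
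\begin{equation}\label{Eq:LargeT}
\sigma_T(B_a,B_{b^*})\le46\,d^{(1/b-1/2)_+-1/a}\,e^{1-T/(17d)}\qquad(T\ge17d).
\end{equation}

\paragraph{Mixture of entropies.}
Let $K$ be the probability simplex in $\R^k$, let $Y$ be its relative interior, and let $\nu$ be uniform. Take $\X=K\times\{0\}$, answers $\ell(x,y)=\ip gx$ with $\|g\|_\infty\le1$, and $Q_\ell=0$. For an integer $n\ge1$, let
\[
h(x,y)=n\,\KL(x\|y).
\]
With $\bar x=\frac{x+x'}2$, the expression in (a) equals $n\KL(x\|\bar x)+n\KL(x'\|\bar x)$. By Pinsker's inequality it is at least $\frac n4\|x-x'\|_1^2$, so (a) holds with $s=\sqrt{12/n}$.

For (b) we use a Dirichlet integral, as in the analysis of universal portfolios~\cite{CO}. Since $\Gamma(t+1)\ge(t/e)^t$, every $u\in K$ satisfies
\[
\int e^{-h(u,y)}d\nu(y)=\frac{(k-1)!}{(n+k-1)!}\prod_{i=1}^k\frac{\Gamma(nu_i+1)}{u_i^{nu_i}}\ge\Big(\frac{n}{e(n+k)}\Big)^n.
\]
Take $x=u$, and draw $y$ from the law proportional to $e^{-h(u,y)}d\nu$. By the equality case of~\eqref{Eq:Gibbs}, (b) holds with $H=n\log(e+ek/n)$.

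For $k=2d$, the map $(u^+,u^-)\mapsto u^+-u^-$ sends $K$ onto $B_1$, and an answer $g$ lifts to $(g,-g)$. Therefore
\begin{equation}\label{Eq:Entropy}
\sigma_T(B_1,B_\infty)\le\frac7{\sqrt n}\qquad\text{if }T>16n\log\Big(e+\frac{2ed}{n}\Big).
\end{equation}

\paragraph{Mixture of weighted norms.}
The next example covers the mismatched case. We split each answer into its large and small entries. A Laplace variable handles the large entries, and an $\ell_b$ norm with random weights handles the small ones.

\begin{proposition}\label{Prop:Weighted}
Let $1\le a\le b\le2$ with $b>1$. In every dimension, for all integers $n\ge1$ and $T>48n$,
\[
\sigma_T(B_a,B_{b^*})\le\frac{184}{\sqrt{b-1}}\;n^{1/b-1/a-1/2}.
\]
\end{proposition}
\begin{proof}
Put $q=b^*\ge2$, $\lambda=n^{1/b-1/2}$, $s=46\lambda/\sqrt{b-1}$ and $K=n^{1/a}B_a$. We integrate over pairs $(y,v)\in Y=\R^d\times[1,\infty)^d$. Let $\nu$ be the law of $(\eta,\zeta)$, where $\eta$ is the Laplace vector above, each $\zeta_i-1$ is standard exponential, and all coordinates are independent. Define
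\[
h(x,y,v)=\lambda^{-2}\|x\|_v^2,\qquad \|x\|_v=\Big(\sum_i|x_i|^bv_i^{1-b}\Big)^{1/b}.
\]
Each summand is the perspective of $|\cdot|^b$, and $t\mapsto t^{2/b}$ is convex and increasing. So $h$ is jointly convex.

We play on $\X=\{(u,u,0):u\in K\}$. The set $\G$ consists of the functionals
\[
\ell(x,y,v)=\ip{g''}{x}+\ip{g'}{y},\qquad
\|g'\|_2\le\lambda,\quad\|g''\|_q\le1,\quad\|g''\|_\infty\le n^{-1/q},
\]
and the penalty is $Q_\ell(y,v)=\frac1{96}\sum_i|g''_i|^qv_i$.

\emph{Condition (a).} The norm $\|\cdot\|_v$ is isometric to $\ell_b$. The uniform convexity inequality for $\ell_b$~\cite{BCL} therefore reads
\[
\|x\|_v^2+\|x'\|_v^2-2\big\|\tfrac{x+x'}2\big\|_v^2\ge\frac{b-1}2\|x-x'\|_v^2.
\]
In particular, $h$ is strictly convex in $x$. If $Q_\ell\le1$, then H\"older's inequality gives
\[
\ip{g''}{x-x'}\le\Big(\sum_i|g''_i|^qv_i\Big)^{1/q}\|x-x'\|_v\le\sqrt{96}\,\|x-x'\|_v.
\]
So the expression in (a) is at least $(b-1)s^2/(192\lambda^2)\ge3$.

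\emph{Condition (b).} Given $u\in K$, let $\hat u_i=|u_i|$ if $|u_i|>1$, and $\hat u_i=0$ otherwise. Take $w=(u,\,u+\eta,\,\zeta+\hat u)$, so that $v=\zeta+\hat u$. Each of the three numbers
\[
\min\{|u_i|,u_i^2\},\qquad \hat u_i,\qquad |u_i|^bv_i^{1-b}
\]
is at most $|u_i|^a$, and $\sum_i|u_i|^a\le n$. Shifting an exponential variable by $\hat u_i$ costs relative entropy $\hat u_i$. With~\eqref{Eq:Laplace}, the total relative entropy is at most $2n$. Also $h(w)\le\lambda^{-2}n^{2/b}=n$, so we may take $H=3n$. Finally,
\[
\EE\,Q_\ell\le\frac{2\|g''\|_q^q+\|g''\|_\infty^q\|\hat u\|_1}{96}\le\frac1{32},\qquad
\frac{\EE|\ip{g'}{\eta}|}{s}\le\frac{\sqrt2\lambda}{s}\le\frac1{32}.
\]

Proposition~\ref{Prop:Mix} and Lemma~\ref{Lem:Feas} now give a strategy of margin $4s$ whose proposals have the form $(z,z,0)$. Any $g\in B_q$ splits as $g'+g''$, where $g'$ keeps the entries of absolute value greater than $n^{-1/q}$. There are at most $n$ such entries, so $\|g'\|_2\le n^{1/2-1/q}=\lambda$. The resulting $\ell$ lies in $\G$, and $\ell(z-u,z-u,0)=\ip{g}{z-u}$. Hence $\sigma_T(K,B_q)\le4s$. Dividing by $n^{1/a}$ proves the claim.
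\end{proof}

\section{Lower bounds via nested smoothing}\label{Sec:Lower}

A standard way to build a hard smooth function is to smooth a maximum of shifted affine functions~\cite{GN,GKNS,CGM}. Pieces chosen later must leave no trace near earlier queries. In general norms, the known smoothings with this property have derivatives that grow logarithmically with the number of pieces.

We observe that the requirement is one-sided: a piece must be hidden only by \emph{earlier} pieces. This lets us use an exponential tail on the other side.

\subsection{A one-sided smooth maximum}

Fix a smooth nonincreasing function $\chi$ with $\chi(t)=-t$ for $t\le-1$ and $\chi(t)=0$ for $t\ge0$. Let
\[
c_0=\int_{-\infty}^0e^{-\chi}<2,\qquad \phi(t)=\int_{-\infty}^{t-c_0}e^{-\chi}.
\]
Then $\phi$ is convex, $0<\phi'\le1$, $\phi(t)\ge\max\{t,0\}$, and $\phi(t)=t$ for $t\ge2$. Each derivative of $\chi$ is bounded, so there are constants $C_j$ with
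\begin{equation}\label{Eq:Phi}
|\phi^{(j)}|\le C_j\,\phi'\qquad(j\ge2).
\end{equation}
Put $M(\alpha,\beta)=\beta+\phi(\alpha-\beta)$, and define
\[
S_1(v_1)=v_1,\qquad S_n(v_1,\dots,v_n)=M\big(v_1,\;S_{n-1}(v_2,\dots,v_n)-3\big).
\]

\begin{lemma}\label{Lem:Smooth}
The function $S_n$ is smooth and convex, and has the following properties.
\begin{enumerate}
\item[(i)] $\max_t\{v_t-3(t-1)\}\le S_n(v)\le\max_tv_t$.
\item[(ii)] If $v_k<v_t+1$ for all $k>t$, then $S_n(v)=S_t(v_1,\dots,v_t)$.
\item[(iii)] For each $j\ge1$ there is a constant $A_j$, independent of $n$, such that $\|\nabla^jS_n\|\le A_j$ everywhere, with respect to the $\ell_\infty$ norm.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $M$ is convex, nondecreasing in both arguments, and at least $\max\{\alpha,\beta\}$. It equals $\alpha$ when $\alpha\ge\beta+2$. Convexity and (i) follow by induction, using $M(\alpha,\alpha-3)=\alpha$ for the upper bound.

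In case (ii) with $t<n$, property (i) gives $S_{n-t}(v_{t+1},\dots,v_n)-3<v_t-2$. So $S_{n-t+1}(v_t,\dots,v_n)=v_t$, which proves (ii).

For (iii), the gradient of $S_n$ is a probability vector, so we may take $A_1=1$. Let $j\ge2$, and suppose that $A_1,\dots,A_{j-1}$ have been found. Write $S_n=S_{n-1}-3+\phi(\psi)$ with $\psi=v_1-S_{n-1}+3$. By Fa\`a di Bruno's formula,
\[
\nabla^jS_n=\big(1-\phi'(\psi)\big)\nabla^jS_{n-1}
+\sum_{\mathcal P}\phi^{(|\mathcal P|)}(\psi)\bigotimes_{I\in\mathcal P}\nabla^{|I|}\psi,
\]
where $\mathcal P$ runs over the partitions of $\{1,\dots,j\}$ with at least two blocks. We have $\|\nabla\psi\|\le2$ and $\|\nabla^i\psi\|\le A_i$ for $2\le i<j$. By~\eqref{Eq:Phi}, the sum has norm at most $\phi'(\psi)A_j$, for a constant $A_j$ that depends only on $j$. Therefore
\[
\|\nabla^jS_n\|\le\big(1-\phi'(\psi)\big)\|\nabla^jS_{n-1}\|+\phi'(\psi)A_j.
\]
Since $\nabla^jS_1=0$, induction on $n$ finishes the proof.
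\end{proof}

\subsection{From Lipschitz to smooth objectives}

\begin{theorem}\label{Thm:Lower}
For every norm, every $\X$, every $p>1$ and every $N\ge1$,
\[
\Err_p(N)\ge c_p\,\frac{\Err_1(N)^p}{N^{p-1}},
\]
where $c_p>0$ depends only on $p$.
\end{theorem}
\begin{proof}
Let $\delta>0$. For $1$-Lipschitz affine functions $\ell_1,\dots,\ell_t$, put
\[
F_t(x)=\delta\,S_t\big(\ell_1(x)/\delta,\dots,\ell_t(x)/\delta\big).
\]
With $A=\max\{2A_r,A_{r+1}\}$, Lemma~\ref{Lem:Smooth}(iii) gives
\[
\|\nabla^rF_t(x)-\nabla^rF_t(y)\|\le A\delta^{1-r}\min\Big\{1,\frac{\|x-y\|}\delta\Big\}\le A\delta^{1-p}\|x-y\|^{p-r}.
\]
Thus $\kappa F_t\in\F_p(1)$ for $\kappa=\delta^{p-1}/A$.

Take any method that makes $N$ calls and has error at most $\varepsilon$ on $\F_p(1)$. We use it to minimize $f\in\F_1(1)$. When it asks about $x_t$, we call the oracle of $f$ at $x_t$ and obtain an affine function $\ell_t\le f$ with $\ell_t(x_t)=f(x_t)$. We reply with the value and derivatives of $\kappa F_t$ at $x_t$. At the end we return its output $x_{N+1}$.

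For the analysis, let $\ell_{N+1}$ support $f$ at $x_{N+1}$, and let $F=F_{N+1}$. For $k>t$ we have $\ell_k(x_t)\le f(x_t)=\ell_t(x_t)$. By Lemma~\ref{Lem:Smooth}(ii), $F=F_t$ near $x_t$. So all our replies are correct for $\kappa F$, and $F(x_{N+1})\le\min_\X F+\varepsilon/\kappa$.

By Lemma~\ref{Lem:Smooth}(i), $F\le f$ and $F(x_{N+1})\ge f(x_{N+1})-3N\delta$. Since $f$ was arbitrary,
\[
\Err_1(N)\le3N\delta+A\delta^{1-p}\varepsilon.
\]
We may assume $\Err_1(N)>0$. The choice $\delta=\Err_1(N)/(6N)$ proves the theorem, with $c_p=6^{1-p}/(2A)$.
\end{proof}

The same proof applies if each call reveals the germ of the objective at the query point.

\subsection{Lower bounds for Lipschitz objectives}

To apply Theorem~\ref{Thm:Lower}, we use a form of the nested cube construction of Nemirovski and Yudin~\cite{NY}. Appendix~\ref{App:Cube} contains a proof that allows calls outside $\X$.

\begin{lemma}\label{Lem:Cube}
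Suppose that a linear map $P\colon\R^d\to\R^m$ satisfies $\|Px\|_\infty\le\|x\|$ and $P\X\supseteq[-\rho,\rho]^m$. Then $\Err_1(N)\ge\frac{\rho}{32}\,16^{-N/m}$.
\end{lemma}

The cutting game itself also gives a lower bound in every geometry, at a quadratic cost in the number of rounds. The proof is in Appendix~\ref{App:Converse}.

\begin{proposition}\label{Prop:Converse}
If $\Err_1(N)<\sigma$, then $\sigma_T\le2\sigma$ for $T=(N+1)\lceil3(N+1)\log(2+D/\sigma)\rceil$.
\end{proposition}

With Theorem~\ref{Thm:Lower}, this shows that a fast method of any order yields a good cutting strategy. We do not know whether the quadratic cost can be avoided for every norm and every convex set. The next section shows that for $\ell_a$ balls and $\ell_b$ norms only constants are lost.

\section{Optimal rates on $\ell_a$ balls}\label{Sec:Rates}

Let $\X=B_a$ and $\|\cdot\|=\|\cdot\|_b$, and recall $\omega$ from~\eqref{Eq:Omega}. We need one more geometric fact, which we prove in Appendix~\ref{App:Shadow} by standard constructions.

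\begin{lemma}\label{Lem:Shadow}
For every $1\le n\le d$, the hypothesis of Lemma~\ref{Lem:Cube} holds with some $m\ge n/200$ and $\rho=\omega(n)/8$.
\end{lemma}

\begin{theorem}\label{Thm:Main}
Let $1\le a,b\le\infty$ and $p\ge1$. There are $c,C>0$, depending only on $a,b,p$, such that for all $d,N\ge1$, with $n=\min\{N,d\}$,
\[
c\,\frac{\omega(n)^p}{N^{p-1}}\,e^{-CN/d}\;\le\;\Err_p(N)\;\le\;C\,\frac{\omega(n)^p}{N^{p-1}}\,e^{-cN/d}.
\]
\end{theorem}
\begin{proof}
\emph{Lower bound.} Since $N/n\le1+N/d$, Lemmas~\ref{Lem:Cube} and~\ref{Lem:Shadow} give the bound for $p=1$. Theorem~\ref{Thm:Lower} extends it to $p>1$.

\emph{Upper bound.} We first check that $\sigma_T\le C\omega(T)$ for $T\le d$. When $a\le b$, the proposal $z=0$ gives $\sigma_T\le1$, which covers bounded $T$.
\begin{itemize}
\item If $a\le b\le2$ and $b>1$, use Proposition~\ref{Prop:Weighted}.
\item If $a\le2<b$, use the previous case and $B_{b^*}\subseteq B_2$.
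\item If $2<a\le b$, use~\eqref{Eq:MD} and $B_{b^*}\subseteq B_{a^*}$.
\item If $a>b>1$, use the case $(b,b)$ and $B_a\subseteq d^{1/b-1/a}B_b$.
\item If $a>b=1$, let $k=\min\{a,2\}$. Use the case $(k,k)$, together with $B_a\subseteq d^{1/k-1/a}B_k$ and $B_\infty\subseteq d^{1-1/k}B_{k^*}$.
\item If $a=b=1$, let $\Lambda=\log(ed/T)\ge1$ and $k=\lfloor\gamma T/\Lambda\rfloor$, for a small absolute constant $\gamma$. If $k=0$, then $\omega(T)\ge\sqrt\gamma$ and $\sigma_T\le1$ suffices. Otherwise
\[
k\log\Big(e+\frac{2ed}k\Big)\le\frac{\gamma T}{\Lambda}\log\Big(e+\frac{2\Lambda e^\Lambda}{\gamma}\Big)\le\gamma T\Big(2+\log\frac3\gamma\Big)<\frac T{16}.
\]
So~\eqref{Eq:Entropy} gives $\sigma_T\le\min\{1,7/\sqrt k\}\le C\omega(T)$.
\end{itemize}
In every case $\omega(d)=d^{(1/b-1/2)_+-1/a}$. We use monotonicity for $d<T<17d$ and~\eqref{Eq:LargeT} for $T\ge17d$, and conclude that
\[
\sigma_T\le C\,\omega(\min\{T,d\})\,e^{-T/(17d)}\qquad\text{for all }T\ge1.
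\]
For $p=1$, the upper bound now follows from~\eqref{Eq:Lip}.

Let $p>1$. From~\eqref{Eq:Omega} we have $\omega(n')\le(n/n')\,\omega(n)$ for $1\le n'\le n$. If $N<8$, the output of a single Taylor step requires one call, and~\eqref{Eq:Init} gives the claim. If $N\ge8$, then $\omega(\min\{2^{J-i},d\})\le2^{i+4}\omega(n)$. By~\eqref{Eq:Weights},
\[
\bar\sigma_N\le C\,2^{p+3}\,\omega(n)\exp\Big(-\frac{2^J}{17pd}\Big).
\]
Since $2^J>N/16$, Theorem~\ref{Thm:Upper} completes the proof.
\end{proof}

For $p>1$, multiplying $N$ by a large constant brings the upper bound below the original lower bound. Theorem~\ref{Thm:Main} therefore determines the number of calls needed for any given accuracy, up to a factor that depends only on $a$, $b$ and $p$.

\appendix
\section{Deferred proofs}

\subsection{Proof of Lemma~\ref{Lem:Step}}\label{App:Step}

The objective in~\eqref{Eq:Step} is the sum of a smooth function and a convex function. By first-order optimality, there is a subgradient $\xi$ of $\frac1p\|\cdot\|^p$ at $y^+-x$ such that
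\[
\ip{\nabla f_r(y^+;x)+2L\xi}{u-y^+}\ge0\qquad\text{for all }u\in\X.
\]
Any such subgradient satisfies $\|\xi\|_*=\rho^{p-1}$ and $\ip{\xi}{y^+-x}=\rho^p$. Define
\[
g=\nabla f(y^+)-\nabla f_r(y^+;x)-2L\xi.
\]
Taylor's formula for $\nabla f$ gives $\|\nabla f(y^+)-\nabla f_r(y^+;x)\|_*\le L\rho^{p-1}$, and the first two claims follow. For the third, $\ip{g}{u-y^+}\le\ip{\nabla f(y^+)}{u-y^+}\le f(u)-f(y^+)$. \qed

\subsection{Proof of Lemma~\ref{Lem:Cube}}\label{App:Cube}

Treat the output as query number $N+1$. Add arbitrary queries so that there are $J=\lfloor N/m\rfloor+1$ blocks of $m$ queries. Let $r_k=4^{-k}\rho$, $\beta_1=0$ and $\beta_{k+1}=\beta_k+4^{-k}r_k/3$. Starting from $c_0=0$, block $k$ will choose a point $c_k\in c_{k-1}+\{-r_k,r_k\}^m$. The objective will be
\[
f(x)=\max_{k\le J}\varphi_k(Px),\qquad\varphi_k(v)=\beta_k+4^{-k}\|v-c_k\|_\infty,
\]
which lies in $\F_1(1)$. For $l>k$ we have $\|c_l-c_k\|_\infty\le r_k/3$ and $\beta_l-\beta_k\le\frac{16}{45}4^{-k}r_k$.

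Consider a query $x$ in block $k$, and let $v=Px$. Among the coordinates of $c_k$ not yet fixed, take one that maximizes $|v_i-c_{k-1,i}|$. Fix it so that $|v_i-c_{k,i}|=|v_i-c_{k-1,i}|+r_k$. Whatever we choose later, $s=\|v-c_k\|_\infty$ is attained at a coordinate that is already fixed, and $s\ge r_k$. For $l>k$,
\[
\varphi_l(v)\le\beta_k+\tfrac{16}{45}4^{-k}s+4^{-k-1}\cdot\tfrac43s<\varphi_k(v).
\]
So the choices made so far determine $f(x)$ and a subgradient at $x$, and we return them.

Every query in block $k$ satisfies $f(x)\ge\beta_k+4^{-k}r_k\ge\beta_J+\frac12\,16^{-J}\rho$. On the other hand, $c_J\in P\X$ and $\varphi_k(c_J)\le\beta_J$ for all $k$, so $f^*\le\beta_J$. The claim follows because $J\le1+N/m$. \qed

\subsection{Proof of Proposition~\ref{Prop:Converse}}\label{App:Converse}

Translate so that $0\in\X$, and fix a method with $N$ calls and error less than $\sigma$ on $\F_1(1)$. During the game, let $V$ be the convex set of points $u\in\X$ with $\ip{g_t}{z_t-u}>2\sigma$ in all rounds so far. We must make $V$ empty.

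We play $N+1$ phases. In phase $k$, let $x_k$ be the next query of the method (its output if $k=N+1$), and let $W_k$ be the span of $x_1,\dots,x_k$. Start with the ball of radius $D+2\sigma$ in $W_k$. While the current set is nonempty, propose its centroid $z$, and keep the points $x$ with $\ip{g}{z-x}>0$. By Gr\"unbaum's inequality~\cite{Gru}, each round keeps at most a fraction $1-1/e$ of the volume.

If a point of $V$ is within distance $\sigma$ of $W_k$, then a ball of radius $\sigma$ in $W_k$ survives. After at most $\lceil3k\log(2+D/\sigma)\rceil$ rounds this is impossible. If $V$ is still nonempty, separation then gives a functional $\lambda_k$ of norm $1$ that vanishes on $W_k$ and is at most $-\sigma$ on $V$. We answer the query $x_k$ according to $\max_{j\le k}\lambda_j$.

Suppose $V$ is nonempty after all phases, and let $f=\max_{j\le N+1}\lambda_j$. Since $\lambda_j(x_k)=0$ for $j\ge k$, all our answers are valid for $f$, and $f(x_{N+1})\ge0$. But $f\le-\sigma$ on $V$, which contradicts the guarantee of the method. \qed

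\subsection{Proof of Lemma~\ref{Lem:Shadow}}\label{App:Shadow}

\paragraph{Sign matrices.}
For $n\ge1$ and $m=\lceil n/100\rceil$, there are vectors $s_1,\dots,s_n\in\{\pm1\}^m$ such that
\begin{equation}\label{Eq:Signs}
\frac1n\sum_{i=1}^n|\ip{s_i}{\lambda}|\ge\frac{\|\lambda\|_2}4\ge\frac{\|\lambda\|_1}{4\sqrt m}\qquad\text{for all }\lambda\in\R^m.
\end{equation}
This is a familiar estimate of Kashin type, and it is trivial for $m=1$. Otherwise $m\le n/50$, and we choose the $s_i$ independently and uniformly. For $\|\lambda\|_2=1$, Khintchine's inequality gives $\EE|\ip{s_i}{\lambda}|\ge1/\sqrt3$. By symmetrization and contraction~\cite{LT},
\[
\EE\sup_{\|\lambda\|_2=1}\Big(\EE|\ip{s_1}{\lambda}|-\frac1n\sum_i|\ip{s_i}{\lambda}|\Big)\le\frac2n\,\EE\Big\|\sum_is_i\Big\|_2\le2\sqrt{\frac mn}<0.3.
\]
So some choice satisfies~\eqref{Eq:Signs}.

Below we use the fact that a compact convex set contains $[-\rho,\rho]^m$ exactly when its support function is at least $\rho\|\cdot\|_1$.

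\paragraph{The case $(a,b)\ne(1,1)$.}
Let $k=1$ if $a\le b$, and $k=\lfloor d/n\rfloor$ if $a>b$. Choose $n$ disjoint blocks of $k$ coordinates. Let $P_1\colon\R^d\to\R^n$ sum each block and multiply by $k^{1/b-1}$. Then $\|P_1x\|_b\le\|x\|_b$. Vectors that are constant on blocks show that $P_1B_a$ contains the $\ell_a$ ball of radius $k^{1/b-1/a}$. Hence it contains the cube of radius $k^{1/b-1/a}n^{-1/a}$.

If $b\ge2$, take $P=P_1$. If $b<2$, let $S$ be the matrix with columns $s_i$, and take $P=n^{1/b-1}SP_1$. The rows of $n^{1/b-1}S$ have unit $\ell_{b^*}$ norm. By~\eqref{Eq:Signs}, $S[-1,1]^n$ contains the cube of radius $\sqrt n/4$. In both cases $\|Px\|_\infty\le\|x\|_b$, and $PB_a$ contains a cube of dimension at least $n/100$ and radius
\[
\tfrac14(kn)^{1/b-1/a}\,n^{-1/\max\{b,2\}}\ge\omega(n)/8.
\]

\paragraph{The case $a=b=1$.}
Let $k=\min\{n,\,1+\lfloor\log_2(d/n)\rfloor\}$, $n'=\lfloor n/k\rfloor$ and $m'=\lceil n'/100\rceil$. Take $s_1,\dots,s_{n'}\in\{\pm1\}^{m'}$ as in~\eqref{Eq:Signs}, and put $m=km'\ge n/200$.

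Let the columns of $P$ be the vectors $(s_i,\pm s_i,\dots,\pm s_i)\in\R^m$, over all $i$ and all signs. There are $n'2^{k-1}\le d$ of them, and we pad with zero columns. Then $\|Px\|_\infty\le\|x\|_1$. At $\lambda=(\lambda_1,\dots,\lambda_k)$, the support function of $PB_1$ is
\[
\max_i\sum_{j=1}^k|\ip{s_i}{\lambda_j}|\ge\sum_{j=1}^k\frac1{n'}\sum_i|\ip{s_i}{\lambda_j}|\ge\frac{\|\lambda\|_1}{4\sqrt{m'}}\ge\frac14\sqrt{\frac kn}\,\|\lambda\|_1.
\]
Since $k\ge\min\{n,\frac12\log(ed/n)\}$, the last coefficient is at least $\omega(n)/8$. \qed

\begin{thebibliography}{99}\small
\bibitem{ABJS} D.~Adil, B.~Bullins, A.~Jambulapati and A.~Sidford. Convex optimization with $p$-norm oracles. Preprint, 2024.
\bibitem{ASS} Y.~Arjevani, O.~Shamir and R.~Shiff. Oracle complexity of second-order methods for smooth convex optimization. \emph{Math. Program.} 178, 2019.
\bibitem{Baes} M.~Baes. Estimate sequence methods: extensions and approximations. Manuscript, ETH Z\"urich, 2009.
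\bibitem{BCL} K.~Ball, E.~Carlen and E.~Lieb. Sharp uniform convexity and smoothness inequalities for trace norms. \emph{Invent. Math.} 115, 1994.
\bibitem{BGMM} B.~Bullins, C.~Guzm\'an, D.~Mart\'inez-Rubio and M.~Molina. The first-order oracle complexity of Lipschitz convex optimization in nondual settings. arXiv:2609.20687, 2026.
\bibitem{Car} Y.~Carmon, D.~Hausler, A.~Jambulapati, Y.~Jin and A.~Sidford. Optimal and adaptive Monteiro--Svaiter acceleration. \emph{NeurIPS}, 2022.
\bibitem{CGM} J.~P.~Contreras, C.~Guzm\'an and D.~Mart\'inez-Rubio. Non-Euclidean high-order smooth convex optimization. arXiv:2411.08987, 2024.
\bibitem{CO} T.~Cover and E.~Ordentlich. Universal portfolios with side information. \emph{IEEE Trans. Inform. Theory} 42, 1996.
\bibitem{GKNS} A.~Garg, R.~Kothari, P.~Netrapalli and S.~Sherif. Near-optimal lower bounds for convex optimization for all orders of smoothness. \emph{NeurIPS}, 2021.
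\bibitem{Gas} A.~Gasnikov et al. Near optimal methods for minimizing convex functions with Lipschitz $p$-th derivatives. \emph{COLT}, 2019.
\bibitem{Gru} B.~Gr\"unbaum. Partitions of mass-distributions and of convex bodies by hyperplanes. \emph{Pacific J. Math.} 10, 1960.
\bibitem{Guz} C.~Guzm\'an. Open problem: The oracle complexity of smooth convex optimization in nonstandard settings. \emph{COLT}, 2015.
\bibitem{GN} C.~Guzm\'an and A.~Nemirovski. On lower complexity bounds for large-scale smooth convex optimization. \emph{J. Complexity} 31, 2015.
\bibitem{KG} D.~Kovalev and A.~Gasnikov. The first optimal acceleration of high-order methods in smooth convex optimization. \emph{NeurIPS}, 2022.
\bibitem{LT} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.
\bibitem{Log} T.~Loginov, A.~Gasnikov, Y.~Dorn, A.~Shestakov, N.~Tupitsa, O.~Osmanov and D.~Dvinskikh. The complexity of convex optimization with mismatched geometry. arXiv:2609.32910, 2026.
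\bibitem{MBGM} D.~Mart\'inez-Rubio, B.~Bullins, C.~Guzm\'an and M.~Molina. Near-optimal acceleration for smooth $\ell_p/\ell_q$ nondual convex first-order oracle optimization. arXiv:2609.21880, 2026.
\bibitem{MG} D.~Mart\'inez-Rubio and C.~Guzm\'an. Stable movement for nondual Lipschitz convex optimization: Efficiency and nearly optimal oracle rates. arXiv:2609.20701, 2026.
\bibitem{MS} R.~Monteiro and B.~Svaiter. An accelerated hybrid proximal extragradient method for convex optimization and its implications to second-order methods. \emph{SIAM J. Optim.} 23, 2013.
\bibitem{NY} A.~Nemirovski and D.~Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem{Nes08} Y.~Nesterov. Accelerating the cubic regularization of Newton's method on convex problems. \emph{Math. Program.} 112, 2008.
\bibitem{OG} M.~Obozov and A.~Gasnikov. Optimal oracle complexity across all dimensions with quadratic work per iteration. arXiv:2612.37288, 2026.
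\bibitem{Ouy} Y.~Ouyang. An $O(1/T^3)$ algorithm for minimizing convex quadratic functions over the $L_1$ ball. arXiv:2609.10314, 2026.
\bibitem{Pre} A.~Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34, 1973.
\bibitem{WW} A.~Wibisono and A.~C.~Wilson. On accelerated methods in optimization. arXiv:1509.03616, 2015.
\end{thebibliography}

\end{document}
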